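\documentclass[10pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage[a4paper]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem,hyperref}
\setlist[enumerate,1]{itemsep=0pt,label=(\alph*)}
\numberwithin{equation}{section}

\theoremstyle{definition}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{corollary}[thm]{Corollary}
\newtheorem{example}[thm]{Example}

\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\ii}{\mathrm i}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\taucov}{\tau_{\mathrm{cov}}}
\newcommand{\tcov}{t_{\mathrm{cov}}}
\newcommand{\thit}{t_{\mathrm{hit}}}
\newcommand{\trel}{t_{\mathrm{rel}}}
\newcommand{\tc}{t_{\circ}}
\newcommand{\sL}{\mathsf L}
\newcommand{\sB}{\mathsf B}
\DeclareMathOperator{\Aut}{Aut}

\begin{document}

\title[First-order cover times]{On the first-order law of the cover time of vertex-transitive graphs}
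\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine to first order the law of the cover time of every finite vertex-transitive graph of bounded degree. It depends only on the number $n$ of vertices, the maximal hitting time $\thit$ and the relaxation time $\trel$. Either the cover time is concentrated around $(\thit-\frac{\pi^2}{2}\trel)\log n$, or it rescales to the first time at which the local time of Brownian motion on a circle exceeds a given level everywhere. In particular, Matthews' bound $\thit\log n$ is asymptotically sharp if and only if $\trel=o(\thit)$. This answers two questions of Hermon and extends the theorem of Dembo, Peres, Rosen and Zeitouni on the two-dimensional torus. Following Berestycki, Hermon and Teyssier, we derive heat kernel estimates from the finitary Gromov theorem of Tessera and Tointon. The new point is that these estimates can be made asymptotically exact.
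\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Context}

Let $\Gamma$ be a finite connected vertex-transitive graph with $n$ vertices and diameter $D$. Let $(X_t)_{t\ge0}$ be the rate-one simple random walk on $\Gamma$, started at a vertex $o$, and let $T_x$ be the hitting time of $x$. The \textbf{cover time} is
\[
\taucov=\max_{x\in\Gamma}T_x .
\]
We write $\tcov=\E\taucov$ and $\thit=\max_{x,y}\E_xT_y$, and $\trel$ for the inverse of the spectral gap. This paper is about the leading order of $\taucov$ as $n\to\infty$, constant included.

The basic estimate is the bound of Matthews \cite{Mat}, $\tcov\le\thit(\log n+1)$. Aldous \cite{A83} proved that it is asymptotically sharp for a class of rapidly mixing walks on groups. For graphs of bounded degree, Berestycki, Hermon and Teyssier \cite[Theorem 1.1]{BHT} proved that $\taucov/\thit-\log n$ converges to a Gumbel variable exactly when
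\begin{equation}\label{DC}\tag{DC}
D^2\log n=o(n).
\end{equation}
So Matthews' bound is sharp under \eqref{DC}. Their paper concerns fluctuations, and does not address the leading order when \eqref{DC} fails.

In that regime the leading constant has been found in particular examples. Apart from the cycle, the main ones are the two-dimensional torus, treated by Dembo, Peres, Rosen and Zeitouni \cite{DPRZ}, and the thin tori $\Z_N^2\times\Z_{\lfloor c\log N\rfloor}$, treated by Dembo, Ding, Miller and Peres \cite[Theorem 1.1]{DDMP}. On these tori Matthews' bound is again sharp, although the last points to be visited are strongly correlated. On a general graph with $\thit=o(\tcov)$, the theorems of Ding \cite{Ding} and Zhai \cite{Zhai}, which sharpen \cite{DLP}, reduce the problem to the expected maximum of the Gaussian free field. They do not evaluate that maximum.

Hermon \cite[Questions 2.1 and 2.2]{Her} asked whether there is a general law behind these examples. For a sequence of vertex-transitive graphs, his questions are the following.
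\begin{enumerate}[label=(Q\arabic*)]
\item Does $\trel=o(\thit)$ imply $\tcov\sim\thit\log n$?
\item If the degree is bounded, does $D^2=o(n)$ imply $\tcov\sim\thit\log n$?
\end{enumerate}
In the same paper, refining a criterion of Aldous \cite{A91}, he proved that $\taucov/\tcov\to1$ in probability if and only if $\trel=o(\tcov)$. To our knowledge, neither the value of $\tcov$ throughout this range nor the possible limit laws outside it have been identified.

\subsection{Main results}

Let $\sB$ be a standard Brownian motion on the circle $\R/\Z$, started at $0$, and let $\sL_t(z)$ be its jointly continuous occupation density. For $a\ge0$ set
\[
\Theta(a)=\inf\Big\{t\ge0:\ \min_{z\in\R/\Z}\sL_t(z)>a\Big\}.
\]
Thus $\Theta(0)$ is the cover time of the circle. The relaxation time of $\sB$ is $1/(2\pi^2)$ and its maximal hitting time is $1/4$. This suggests the definitions
\begin{equation}\label{e:a}
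\tc=2\pi^2\trel,\qquad a(\Gamma)=\frac{(\thit-\tc/4)\log n}{\tc}.
\end{equation}

\begin{thm}\label{T:main}
Let $(\Gamma)$ be a sequence of finite connected vertex-transitive graphs of bounded degree, with $n\to\infty$. Then $\liminf a(\Gamma)\ge0$, and the following hold.
\begin{enumerate}
\item If $a(\Gamma)\to\infty$, then
\[
\frac{\taucov}{(\thit-\frac{\pi^2}{2}\trel)\log n}\longrightarrow1\quad\text{in probability.}
\]
\item If $a(\Gamma)\to a<\infty$, then $\taucov/\tc$ converges in distribution to $\Theta(a)$.
\end{enumerate}
In both cases all moments converge as well.
\end{thm}

Every sequence has a subsequence of one of these two types. Every $a\in[0,\infty)$ occurs (Example \ref{ex:torus}), and $\Theta(a)$ is not constant, since it dominates the unbounded variable $\Theta(0)$. So the possible limit laws of $\taucov/\tcov$ in bounded degree are exactly the constant $1$ and the laws of $\Theta(a)/\E\Theta(a)$ for $a\ge0$.

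\begin{corollary}\label{C:main}
For vertex-transitive graphs of bounded degree,
\[
\tcov\sim\thit\log n\qquad\text{if and only if}\qquad\trel=o(\thit).
\]
In particular $\tcov\sim\thit\log n$ whenever $D^2=o(n)$.
\end{corollary}

This answers (Q2), and also (Q1) when the degree is bounded. Without a bound on the degree, the answer to (Q1) is negative.

\begin{prop}\label{P:counter}
There are vertex-transitive graphs with $\trel=o(\thit)$ and $\tcov\le(\frac23+o(1))\thit\log n$.
\end{prop}

All our statements are at first order. We say nothing about fluctuations in case (a) when \eqref{DC} fails.

\subsection{Application to Cayley graphs}

The values of $a(\Gamma)$ below are read off from Corollary \ref{C:thit}, which expresses it through return probabilities.

\begin{example}[Thin tori and Heisenberg quotients]
The torus $\Z_N^2\times\Z_h$ satisfies $\trel=o(\thit)$ for all $1\le h\le N$. Corollary \ref{C:main} therefore contains the cover time results of \cite{DPRZ} for the discrete torus and of \cite{DDMP}. For a non-abelian example, let $h$ divide $N$, and take the Heisenberg group over $\Z_N$ with its central entry reduced modulo $h$. With the usual generators it has $N^2h$ elements and diameter of order $N$. So $\tcov\sim\thit\log n$ as soon as $h\to\infty$, whereas \eqref{DC} requires $h/\log N\to\infty$.
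\end{example}

\begin{example}[Long tori]\label{ex:torus}
Let $\Gamma=\Z_N\times\Z_h$ with $N/\log^2N\lesssim h\le N$. By the local central limit theorem,
\[
\tc\sim2N^2,\qquad a(\Gamma)\sim\frac{2h\log^2N}{\pi N}.
\]
If $h\log^2N/N\to\infty$, then $\tcov\sim\frac4\pi Nh\log^2N$. This agrees with Matthews' bound only when $h\log N/N\to\infty$. If $h\sim cN/\log^2N$, which is the critical case in \cite[Example 1.1]{Her}, then $\taucov/(2N^2)$ converges in distribution to $\Theta(2c/\pi)$. The value $a=0$ is attained by the cycle.
\end{example}

\begin{example}[A cycle times an expander]
Let $\Gamma$ be the product of a bounded degree expander Cayley graph of size $h$ and a cycle of length $N=\lfloor h\log h\rfloor$. The return probability at time $u\le N^2$ is of order at most $(1+u)^{-1/2}(e^{-cu}+1/h)$, and it follows that $a(\Gamma)\asymp1$. Hence $\tcov\asymp\thit\asymp N^2\asymp n\log n$. So $\tcov\asymp n\log n$ does not imply $\thit\asymp n$, which answers \cite[Question 2.7]{Her} in the negative.
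\end{example}

\subsection{Discussion of proof ideas and organisation of paper}

We start from the main idea of \cite{BHT}. The \textbf{finitary Gromov theorem} of Tessera and Tointon \cite{TT1,TT2} forces a transitive graph to have an integer dimension at each scale. This controls the heat kernel, hence hitting times, and hence the cover time. In \cite{BHT} the scales of dimension at most two are an error term, so upper bounds up to constants suffice. Here these scales contribute to the main term.

The difficulty is the following. At two-dimensional scales the return probability at time $u$ is of order $\kappa/u$. Suppose that $\kappa$ could increase by a constant factor halfway through these scales. Then the free field would be a branching random walk with too much variance in its first generations, and Matthews' bound would not be sharp. Volume estimates up to constants cannot exclude this.

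We exclude it with the algebraic form of the structure theorem. We prove that the \textbf{bottom of the spectrum is that of a flat torus}, with relative error $o(1)$ (Proposition \ref{P:spectrum}). When the two-dimensional scales matter, this holds for all eigenvalues below a negative power of $\log n$. Counting lattice points then shows that $\kappa$ does not depend on the scale (Proposition \ref{P:plateau}). The multiples of the shortest lattice vector define a map from $\Gamma$ to a circle, and contribute exactly $\frac{\pi^2}2\trel$ to $\thit$. The rest of $\thit$, multiplied by $\log n$, is the local time needed to cover the part of $\Gamma$ lying above a short arc. This explains both \eqref{e:a} and the variable $\Theta(a)$.

Several tools are borrowed. Lemma \ref{L:proj} is the spectral embedding argument of Lyons and Oveis Gharan \cite{LO}. Passing from a nilpotent to an abelian quotient is an idea of Breuillard and Tointon \cite{BT}, and tori appear as metric scaling limits of transitive graphs in \cite{BFT}. The decomposition into characters is the Floquet--Bloch method, as in \cite{KS}. Lemma \ref{L:cover} is a local form of the arguments of \cite{DLP,Zhai}. Comparing a free field with a branching random walk is standard since \cite{BDG}, and approximation by traces on finite sets is used systematically in \cite{Cro}.

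\medskip\textbf{Organisation of the paper.} Section \ref{S:prelim} collects a priori estimates. Section \ref{S:spectrum} describes the bottom of the spectrum. Section \ref{S:hitting} deduces sharp estimates on return probabilities, hitting times and the free field. Theorem \ref{T:main} and Corollary \ref{C:main} are proved in Section \ref{S:proof}, and Proposition \ref{P:counter} in Section \ref{S:counter}.

\section{Preliminaries}\label{S:prelim}

Throughout, $d$ is the degree, $d(x,y)$ is the graph distance, $V(r)$ is the size of a ball of radius $r$, and
\[
\ell=\log n .
\]
The constants in $O(\cdot)$, $\lesssim$ and $\asymp$, and the word ``bounded'', may depend on the degree bound. We always assume that $n$ is large.

\subsection{Hitting times}

Let $P$ be the transition matrix, and let $0=\lambda_1<\lambda_2\le\dots\le\lambda_n\le2$ be the eigenvalues of $I-P$. Write $p_u(x,y)=\P_x(X_u=y)$ and $p_u=p_u(o,o)$. By transitivity, $np_u=\sum_ie^{-\lambda_iu}$ and $p_u(x,y)\le p_u$. We also have (see \cite[Chapter 2]{AF})
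\begin{equation}\label{e:hit}
\E_xT_y=n\int_0^\infty\big(p_u-p_u(x,y)\big)\dd u .
\end{equation}
Averaging over $x$ gives $\thit\ge\sum_{i\ge2}1/\lambda_i\ge\max(\trel,(n-1)/2)$. Set
\[
b(t)=n\int_0^tp_u\dd u .
\]
Since $p_u\ge e^{-u}$, we have $b(t)\ge n/2$ for $t\ge1$. The integrand in \eqref{e:hit} is nonnegative, so
\begin{equation}\label{e:hitlow}
\E_xT_y\ge b(t)-n\int_0^tp_u(x,y)\dd u\qquad\text{for all }t\ge 0.
\end{equation}
The last term is negligible for distant points:
\begin{equation}\label{e:CV}
n\int_0^{r^2/\ell^2}p_u(x,y)\dd u=o(1)\qquad\text{uniformly over }d(x,y)\ge r\ge\ell^2 .
\end{equation}
Indeed, by time $r^2/\ell^2$ the walk makes more than $e^2r^2/\ell^2$ jumps with probability at most $e^{-\ell^2}$. The Carne--Varopoulos bound $P^k(x,y)\le2e^{-r^2/2k}$ then shows that the integrand is at most $3e^{-\ell^2/15}$.

\subsection{A priori bounds on the heat kernel}

For a normal subgroup $H$ of $\Aut(\Gamma)$, let $\Gamma/H$ be the graph whose vertices are the $H$-orbits, two orbits being adjacent if they contain adjacent vertices. The group $\Aut(\Gamma)/H$ acts transitively on it. Paths in $\Gamma/H$ lift to $\Gamma$, so its balls are the images of the balls of $\Gamma$. We use the following special cases of the results of Tessera and Tointon.

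\begin{thm}\label{T:TT}
Let $\Gamma$ be a finite connected vertex-transitive graph of any degree. The constants in the following statements are absolute.
\begin{enumerate}
\item \cite[Theorem 1.12(i)]{TT2} There is $\varepsilon_0>0$ such that, if $k\in\{1,2\}$ and $V(r)\le\varepsilon_0r^{k+1}V(1)$ for some integer $r\ge1$, then $V(r')\lesssim(r'/r)^kV(r)$ for all $r'\ge r$.
\item \cite[Corollary 2.4]{TT1} If $r$ is a large enough integer and $V(r)\le r^3$, then $\Aut(\Gamma)$ has a normal subgroup $H$ whose orbits have diameter at most $r$, with the following properties. The group $\Aut(\Gamma)/H$ has a nilpotent normal subgroup of bounded step and index, and it acts on $\Gamma/H$ with stabilisers of bounded size.
\item \cite[Corollary 2.5]{TT1} If $D$ is large enough and $n\le D^3$, then $\Aut(\Gamma)$ has a normal subgroup $H$ whose orbits have diameter at most $D^{2/3}$, such that $\Aut(\Gamma)/H$ has an abelian subgroup of bounded index.
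\end{enumerate}
\end{thm}

\begin{lemma}\label{L:vol}
If $s\ge1$ is an integer and $s\le r\le D$, then $V(r)\gtrsim\min\{(r/s)^2V(s),\,rn/D\}$.
\end{lemma}

\begin{proof}
Let $j=\lfloor r/s\rfloor$. Apply Theorem \ref{T:TT}(a) with $k=1$ to the transitive graph obtained by joining vertices at distance at most $s$. Either $V(js)>\varepsilon_0j^2V(s)$, or $n=V(\lceil D/s\rceil s)\lesssim\frac D{js}V(js)$. Since $r/2\le js\le r$, the claim follows.
\end{proof}

\begin{lemma}\label{L:proj}
Let $\Pi$ be a real orthogonal projection which commutes with $P$ and with $\Aut(\Gamma)$. Suppose that $I-P\le\lambda$ on its range. Then $\Pi(o,y)\ge\frac12\Pi(o,o)$ whenever $d(o,y)\le(2d\lambda)^{-1/2}$.
\end{lemma}

\begin{proof}
The diagonal of $\Pi$ is a constant $\nu$. With norms taken for counting measure,
\[
\frac1d\sum_{y\sim x}\|\Pi\delta_x-\Pi\delta_y\|^2=2\big((I-P)\Pi\big)(x,x)\le2\lambda\nu .
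\]
By the triangle inequality, $2\nu-2\Pi(o,y)=\|\Pi\delta_o-\Pi\delta_y\|^2\le2d\lambda\nu\,d(o,y)^2$.
\end{proof}

The projection onto the eigenspace of $\lambda_2$ has row sums zero, so the lemma gives the familiar bound $\trel\le2dD^2$.

\begin{prop}\label{P:heat}
For every integer $1\le s\le D$ and every $0<u\le D^2$,
\begin{equation}\label{e:heat}
p_u\lesssim\frac{s^2}{V(s)\,u}+\frac D{n\sqrt u}+e^{-u/(2ds^2)} .
\end{equation}
In particular $p_u\lesssim1/u+D/(n\sqrt u)$.
\end{prop}

\begin{proof}
Let $\Pi$ project onto the eigenvalues in $[0,\lambda]$, and let $\nu(\lambda)=\Pi(o,o)=\frac1n\#\{i:\lambda_i\le\lambda\}$. Since $\nu(\lambda)=\sum_y\Pi(o,y)^2$, Lemma \ref{L:proj} gives $\nu(\lambda)\le4/V((2d\lambda)^{-1/2})$. By Lemma \ref{L:vol}, for $\lambda\le1/(2ds^2)$,
\[
\nu(\lambda)\lesssim\frac{s^2\lambda}{V(s)}+\frac{D\sqrt\lambda}n+\frac1n .
\]
For larger $\lambda$ use $\nu\le1$. Now substitute into $p_u=\int_0^\infty ue^{-\lambda u}\nu(\lambda)\dd\lambda$. The last claim is the case $s=1$.
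\end{proof}

\subsection{The local time needed to cover a set}

In this subsection the degree is arbitrary. Let $\phi$ be the centred Gaussian field with covariance $\frac n2\int_0^\infty(p_u(x,y)-\frac1n)\dd u$. By \eqref{e:hit},
\[
\E(\phi_x-\phi_y)^2=\E_xT_y .
\]
For $W\subset\Gamma$ put $M(W)=\E\max_{x\in W}\phi_x$ and $C_W=\max_{x\in W}T_x$. We normalise local times as $L_t(x)=n\int_0^t\mathbf 1_{\{X_s=x\}}\dd s$, so that their average over $x$ is $t$.

Start the walk at $v$. Let $\tau(u)=\inf\{t:L_t(v)>u\}$, and let $\eta=\phi-\phi_v$ be independent of the walk. We use two results about fields indexed by $\Gamma$:
\begin{equation}\label{e:RK}
L_{\tau(u)}+\eta^2\overset{d}=(\eta+\sqrt u)^2,\qquad\sqrt{L_{\tau(u)}}\preceq\max(\eta+\sqrt u,0).
\end{equation}
The first is the second Ray--Knight theorem \cite{EKMRS}. The second, where $\preceq$ is stochastic domination, is \cite[Theorem 3.1]{Zhai}; see also \cite{Lupu}.

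\begin{lemma}\label{L:cover}
Let $v\in W\subset\Gamma$ with $|W|\ge2$, and let $\sigma^2=\max_{x\in W}\E_vT_x$. For every starting point and every $\beta\ge1$,
\[
\P\Big(\big|\sqrt{L_{C_W}(v)}-M(W)\big|>3\beta\sigma\Big)\le4e^{-\beta^2/2}.
\]
\end{lemma}

\begin{proof}
Write $M=M(W)$. By Gaussian concentration, $\min_W\eta$ exceeds $-M+\beta\sigma$ with probability at most $e^{-\beta^2/2}$. The same bound holds for the probability that it is below $-M-\beta\sigma$.

For the upper deviation we may start at $v$, since no local time accumulates at $v$ before $T_v$. Let $\sqrt u=M+2\beta\sigma$. If $C_W>\tau(u)$, choose the first $x\in W$, in a fixed order, with $L_{\tau(u)}(x)=0$. By independence, $|\eta_x|\le\sigma$ with conditional probability at least $1/2$. The first part of \eqref{e:RK} therefore gives
\[
\P_v(C_W>\tau(u))\le2\,\P\big(\min\nolimits_W|\eta+\sqrt u|\le\sigma\big)\le2e^{-\beta^2/2}.
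\]

For the lower deviation we may assume $M>3\beta\sigma$. Let $\sqrt u=M-\beta\sigma$. The second part of \eqref{e:RK} gives
\[
\P_v(L_{C_W}(v)\le u)\le\P\big(\min\nolimits_W\eta>-\sqrt u\big)\le e^{-\beta^2/2}.
\]
Let $x\in W$. Under $\P_v$, the variable $L_{T_x}(v)$ is exponential with mean $2\E_vT_x\le2\sigma^2$. By the strong Markov property at $T_x$,
\[
\P_x\big(L_{C_W}(v)\le u-\beta^2\sigma^2\big)\le2e^{-\beta^2/2}.
\]
This extends to any starting point by stopping at the first entrance into $W$. Finally, $u-\beta^2\sigma^2\ge(M-3\beta\sigma)^2$.
\end{proof}

\begin{corollary}\label{C:cover}
The variables $(\sqrt{\taucov}-M(\Gamma))/\sqrt{\thit}$ are tight.
\end{corollary}

\begin{proof}
By \eqref{e:RK}, $L_{\tau(u)}$ has mean $u$ and covariance $4u\,\E\eta_x\eta_y$. So its average $\tau(u)$ has mean $u$ and variance at most $4u\thit$, and hence $\E(\sqrt{\tau(u)}-\sqrt u)^2\le4\thit$. Now apply Lemma \ref{L:cover} with $W=\Gamma$ and $v=o$.
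\end{proof}

\subsection{Local time on the circle}

For an integer $m\ge3$ let $\Theta_m(a)=\inf\{t:\min_i\sL_t(i/m)>a\}$.

\begin{lemma}\label{L:circle}
Fix $a\ge0$. Almost surely, $\Theta$ is continuous at $a$, and $\Theta_m(a)\to\Theta(a)$ as $m\to\infty$.
\end{lemma}

\begin{proof}
Right continuity holds by definition. Suppose that $a>0$ and $\Theta(a-)<\Theta(a)$. Then $\min\sL_t=a$ on a time interval, and a minimiser at the end of that interval is a minimiser throughout it. So there are a time $t$ and a point $z\ne\sB_t$ such that $\sL_t$ has a local minimum of value $a$ at $z$. For a compact interval $I\ni0$ of length less than $1$, let $\mathcal E(I,a)$ be the event that this happens with $z$ in the interior of $I$. It suffices to show that each such event is null.

Let $\P^c$ be the law of Brownian motion on $\R/c\Z$, where $c>|I|$. The event $\mathcal E(I,a)$ depends only on the trace of $\sB$ on $I$. This trace is a reflected Brownian motion which jumps between the endpoints of $I$ at a positive rate, depending on $c$, per unit of local time. Changing the rate gives equivalent laws up to every finite time. So whether $\P^c(\mathcal E(I,a))$ vanishes does not depend on $c$. By scaling, $\P^1(\mathcal E(I,a))=\P^c(\mathcal E(cI,ca))$. Hence if $\P^1(\mathcal E(I,a))>0$, then $\P^1(\mathcal E(cI,ca))>0$ for every $c\in(0,1)$.

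On $\mathcal E(cI,ca)$, the number $ca$ equals $\min_{I'}\sL_t$ for some rational $t$ and some rational arc $I'$. These countably many random variables have only countably many atoms in total, which is a contradiction.

Next, $\Theta_m(a)\le\Theta(a)$. If $0\le a'<a$, continuity of $\sL$ gives $\Theta_m(a)\ge\Theta(a')$ for large $m$. This proves convergence for $a>0$. For $a=0$, lift $\sB$ to $\R$. At time $\Theta_m(0)$ its range has length at least $1-1/m$. Local time is positive in the interior of the range \cite{Ray}, so $\Theta(0)$ is the time at which this length reaches $1$. Convergence follows.
\end{proof}

\section{The bottom of the spectrum}\label{S:spectrum}

Graphs satisfying \eqref{DC} are covered by \cite{BHT}. In this section and the next we therefore assume that
\begin{equation}\label{e:flat}
n\le D^2\ell^2 .
\end{equation}
Then $\log D\asymp\ell$ and $n\le D^3$. By \cite[Lemma 2.13]{BHT}, the latter bound implies $\trel\asymp D^2$.

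Let $s_0=\lceil\ell^4\rceil$. We call $\Gamma$ \emph{thin} if $V(s_0)\le s_0^{5/2}$, and \emph{thick} otherwise. In a thick graph the two-dimensional scales will be negligible, and we only need to understand the largest scales. In a thin graph we need to understand all scales above a power of $\ell$.

\subsection{An abelian quotient}

\begin{prop}\label{P:abelian}
There are a normal subgroup $K$ of $\Aut(\Gamma)$ and an abelian subgroup $A$ of $\Aut(\Gamma)/K$ which acts freely on $\Gamma/K$ with a bounded number of orbits. The $K$-orbits have diameter at most $\Delta$, where $\Delta=Cs_0$ if $\Gamma$ is thin and $\Delta=CD^{2/3}$ if $\Gamma$ is thick, for a constant $C\ge1$.
\end{prop}

\begin{proof}
We first find a normal subgroup $K_0$, with orbits of the required diameter, such that $\Aut(\Gamma)/K_0$ has an abelian normal subgroup $A_0$ of bounded index. In the thick case this is Theorem \ref{T:TT}(c), after passing to the normal core of the abelian subgroup.

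In the thin case apply Theorem \ref{T:TT}(b) with $r=s_0$. Let $N$ be the nilpotent subgroup, with lower central series $N=N_1\supset N_2\supset\cdots$. The elements of $\Aut(\Gamma)/H$ that move the orbit $Ho$ by at most one step form a generating set of bounded size. We measure word length with respect to it. Since stabilisers are bounded, at most $O(V(s_0))=O(s_0^{5/2})$ elements have length at most $s_0$. By Schreier's lemma, $N$ is generated by a bounded set $Y$ of elements of bounded length.

Let $x,y\in Y$, and let $r=\lfloor cs_0\rfloor$ for a small constant $c$. Suppose that $[x,y]$ has order at least $r$ modulo $N_3$. Then the elements
\[
x^iy^j[x,y]^k,\qquad0\le i,j,k<r,
\]
are distinct. Indeed, taking commutators with $y$ and with $x$ modulo $N_3$ determines $i$ and $j$, and then $k$ is determined. These $r^3$ elements have length at most $s_0$, which is impossible. So $[x,y]$ has order less than $s_0$ modulo $N_3$.

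For $j\ge2$, the abelian group $N_j/N_{j+1}$ is generated by the left-normed commutators $[y_1,\dots,y_j]$ with $y_i\in Y$. These are boundedly many and have bounded length. By multilinearity each has order less than $s_0$ modulo $N_{j+1}$. As the step is bounded, every element of $N_2$ has length $O(s_0)$. We take $K_0$ to be the preimage of $N_2$ in $\Aut(\Gamma)$, and $A_0=N/N_2$. The orbit $K_0o$ has diameter $O(s_0)$, and by normality all orbits are isometric.

It remains to make the action free. The group $A_0$ has a bounded number $m_0$ of orbits on $\Gamma/K_0$, and every vertex is within distance $m_0$ of each of them. Since $A_0$ is abelian, the stabiliser of a vertex fixes its whole $A_0$-orbit, and so moves every vertex by at most $2m_0$. Let $F$ be the product of these at most $m_0$ stabilisers. It is normal in $\Aut(\Gamma)/K_0$ and moves every vertex by at most $2m_0^2$. Let $K$ be the preimage of $F$ and let $A=A_0/F$. If $\alpha\in A_0$ fixes an $F$-orbit, then $\alpha$ lies in $F$ times a stabiliser, which is $F$. So $A$ acts freely on $\Gamma/K$.
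\end{proof}

\subsection{Comparison with a flat torus}

Put $\rho=1/\Delta$. We use the inner product $\frac1n\sum_xf(x)\overline{g(x)}$.

\begin{prop}\label{P:spectrum}
There are a bounded integer $k\ge3$, a Euclidean norm on $\R^k$ with $|\theta|\asymp\max_l|\theta_l|$, and a lattice $\Lambda$ containing $2\pi\Z^k$ with index at most $n$, with the following properties.
\begin{enumerate}
\item To each $\theta\in\Lambda$ corresponds a function $e_\theta$ from $\Gamma$ to the unit circle, with $e_{\theta+\theta'}=e_\theta e_{\theta'}$, $e_\theta(o)=1$ and $|e_\theta(x)-e_\theta(y)|\lesssim|\theta|\,d(x,y)$. If $0<|\theta|\le\rho$, its image is a nontrivial subgroup.
\item There are orthonormal eigenfunctions $f_\theta$ of $I-P$, indexed by $\theta\in\Lambda$ with $|\theta|\le\rho$, whose eigenvalues $\lambda_\theta$ and values satisfy
\[
\lambda_\theta=|\theta|^2(1+O(|\theta|)),\qquad f_\theta(x)=e_\theta(x)(1+O(|\theta|)).
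\]
\item On the orthogonal complement of these functions, all eigenvalues are $\gtrsim\rho^2$.
\end{enumerate}
\end{prop}

\begin{proof}
Let $\mathcal H$ be the space of $K$-invariant functions. It is preserved by $P$ and, as $K$ is normal, by $\Aut(\Gamma)$. Let $\Pi$ project onto the span of the eigenfunctions in $\mathcal H^\perp$ with eigenvalue at most $1/(2d\Delta^2)$. By Lemma \ref{L:proj},
\[
0=\sum_{y\in Ko}\Pi(o,y)\ge\tfrac12\Pi(o,o).
\]
So $\Pi=0$, and it remains to study $\mathcal H$.

On $\mathcal H$, the operator $P$ acts as a symmetric stochastic matrix $\bar P$ on $\Gamma/K$. It commutes with $A$, and its entries are multiples of $1/d$. By lifting a spanning tree of the graph of $A$-orbits, choose representatives $x_1=Ko,x_2,\dots,x_m$ of these orbits which form a connected set. Let $\alpha_0$ be the identity. Let $\alpha_1,\dots,\alpha_k$ be the other elements $\alpha\in A$ for which $\bar P(x_i,\alpha x_j)>0$ for some $i,j$. Then $k\le md$, and these elements generate $A$ because $\Gamma/K$ is connected. Put $w_{ijl}=\bar P(x_i,\alpha_lx_j)$.

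Let $\Lambda$ be the set of $\theta\in\R^k$ for which $\alpha_l\mapsto e^{\ii\theta_l}$ extends to a character $\chi_\theta$ of $A$. Then $\Lambda/2\pi\Z^k$ is the dual group of $A$, and has size at most $n$. Set $e_\theta(x)=\chi_\theta(\alpha)$ when $Kx=\alpha x_i$. With the convention $\theta_0=0$, the value of $e_\theta$ is multiplied by some $e^{\ii\theta_l}$ along each edge. This gives (a), once the norm is defined. We define it by
\[
|\theta|^2=\min_{y\in\R^m}\frac1{2m}\sum_{i,j,l}w_{ijl}(y_i-y_j-\theta_l)^2 .
\]
This is a quadratic form. The terms with $l=0$ control all the differences $y_i-y_j$, and every $l\ge1$ appears with some weight at least $1/d$. Hence $|\theta|\asymp\max_l|\theta_l|$.

The space $\mathcal H$ is the orthogonal sum, over the characters $\chi_\theta$, of the $P$-invariant spaces of functions with $f(\alpha x)=\chi_\theta(\alpha)f(x)$. Such a function is determined by $z=(f(x_i))_i\in\mathbb C^m$. Its squared norm is $\frac1m\sum_i|z_i|^2$ and its Dirichlet form is
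\[
\mathcal Q_\theta(z)=\frac1{2m}\sum_{i,j,l}w_{ijl}\,|z_i-e^{\ii\theta_l}z_j|^2 .
\]
The same two remarks about the weights show that, for $z$ of norm one,
\begin{equation}\label{e:coercive}
\max_{i,j}|z_i-z_j|^2+\max_l|1-e^{\ii\theta_l}|^2\lesssim\mathcal Q_\theta(z).
\end{equation}
In particular $\mathcal Q_\theta\gtrsim1$ on unit vectors with $\sum_iz_i=0$, so all eigenvalues of $\mathcal Q_\theta$ except the lowest are $\gtrsim1$. Also, for the representative $\theta\in(-\pi,\pi]^k$ of a character, the lowest eigenvalue $\lambda_\theta$ is $\gtrsim|\theta|^2$. This proves (c).

Now let $|\theta|\le\rho$. The constant vector shows that $\lambda_\theta\lesssim|\theta|^2$. By \eqref{e:coercive}, the unit minimiser with $z_1>0$ has the form $z_i=1+\zeta_i$ with $\zeta_i=O(|\theta|)$. We let $f_\theta$ be the corresponding function. For any $z$ of this form,
\[
\mathcal Q_\theta(z)=\frac1{2m}\sum_{i,j,l}w_{ijl}\,|\zeta_i-\zeta_j-\ii\theta_l|^2+O(|\theta|^3).
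\]
The main term is at least $|\theta|^2$. It equals $|\theta|^2$ for $\zeta=\ii y$, where $y$ is the minimiser with $y_1=0$ in the definition of the norm. This proves (b).

Finally, we can ensure $k\ge3$ by adding orthogonal dummy coordinates in which the lattice is $2\pi\Z$.
\end{proof}

Let $\mu_1\le\dots\le\mu_k$ be the successive minima of $\Lambda$. They are bounded, since $\Lambda\supset2\pi\Z^k$. Minkowski's second theorem and the standard count of lattice points (see \cite[Section 3.5]{TV}) give
\begin{equation}\label{e:lattice}
\mu_1\cdots\mu_j\gtrsim\frac1n\quad(j\le k),\qquad\#\{\theta\in\Lambda:|\theta|\le s\}\asymp\mathcal N(s):=\prod_{j=1}^k\max\Big(1,\frac s{\mu_j}\Big).
\end{equation}
Since $\lambda_2\asymp D^{-2}=o(\rho^2)$, the spectral gap is one of the $\lambda_\theta$. Therefore
\begin{equation}\label{e:mu1}
\mu_1\asymp1/D,\qquad\trel=\mu_1^{-2}(1+O(1/D)).
\end{equation}

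Fix $\theta^*\in\Lambda$ of length $\mu_1$, and define $\vartheta:\Gamma\to\R/\Z$ by $e_{\theta^*}=e^{2\pi\ii\vartheta}$. By Proposition \ref{P:spectrum}(a), $\vartheta(o)=0$ and $\vartheta$ is $O(1/D)$-Lipschitz. Its image is a subgroup containing a nonzero element of size $O(1/D)$, and so is $O(1/D)$-dense.

\section{Sharp estimates on hitting times}\label{S:hitting}

We continue to assume \eqref{e:flat}, so that $\tc\asymp D^2$. Set
\[
u_0=\ell^{12},\qquad t_*=D^2/\ell^4,\qquad b=b(t_*).
\]

\subsection{Return probabilities}

\begin{prop}\label{P:plateau}
There is $\kappa=\kappa(\Gamma)\ge0$, equal to $0$ if $\Gamma$ is thick, such that uniformly over $u_0\le u\le D^2$,
\[
p_u=(1+o(1))\frac\kappa u+O\Big(\frac1{\ell^2u}+\frac D{n\sqrt u}\Big).
\]
\end{prop}

\begin{proof}
If $\Gamma$ is thick, this is \eqref{e:heat} with $s=s_0$. Suppose that $\Gamma$ is thin. Then $u\rho^2\gtrsim\ell^4$, so by Proposition \ref{P:spectrum},
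\begin{equation}\label{e:trace}
np_u=\sum_{\theta\in\Lambda,\ |\theta|\le\rho}e^{-\lambda_\theta u}+O(n^{-10}).
\end{equation}
Let $\Lambda_2$ be the intersection of $\Lambda$ with the plane spanned by two independent vectors of lengths $\mu_1$ and $\mu_2$. Its covolume $\gamma$ is of order $\mu_1\mu_2$. Put $\kappa'=\pi/(n\gamma)$.

Suppose first that $\kappa'\le\ell^{-2}$. By \eqref{e:lattice} and \eqref{e:mu1}, $\mathcal N(s)\lesssim1+Ds+n\kappa's^2+ns^3$ for $s\le1$. So \eqref{e:trace} gives
\[
p_u\lesssim\frac D{n\sqrt u}+\frac{\kappa'}u+u^{-3/2},
\]
and we take $\kappa=0$.

Suppose now that $\kappa'>\ell^{-2}$. By \eqref{e:lattice}, $\mu_3\gtrsim1/(n\mu_1\mu_2)\gtrsim\ell^{-2}$. So $\mu_3>\rho$, and the sum in \eqref{e:trace} involves only points of $\Lambda_2$. For all $s>0$,
\[
\#\{\theta\in\Lambda_2:|\theta|\le s\}=\frac{\pi s^2}\gamma+O\Big(1+\frac s{\mu_1}\Big).
\]
For $s\ge\mu_2$ this follows by tiling the plane with fundamental cells of diameter at most $2\mu_2$. For $s<\mu_2$ both the count and the main term are within the error. Integrating,
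\[
\sum_{\theta\in\Lambda_2}e^{-u'|\theta|^2}=\frac\pi{\gamma u'}+O\Big(1+\frac D{\sqrt{u'}}\Big).
\]
Apply this with $u'=(1\pm O(\rho))u$. The terms with $|\theta|>\rho$ contribute $O(n^{-10})$, again because $u\rho^2\gtrsim\ell^4$. This proves the claim with $\kappa=\kappa'$.
\end{proof}

\begin{corollary}\label{C:concave}
Suppose that $b\gtrsim\tc/\ell$. Then $n\gtrsim D^2/\ell^2$, and uniformly over $u_0\le t\le t_*$,
\[
b(t)\ge\Big(\frac{\log t}\ell-o(1)\Big)b .
\]
If $\Gamma$ is thick, then moreover $b(u_0)=(1-o(1))b$.
\end{corollary}

\begin{proof}
Proposition \ref{P:heat} gives $b\lesssim n\ell+D^2/\ell^2$. Together with $b\gtrsim D^2/\ell$, this yields $n\gtrsim D^2/\ell^2$. With \eqref{e:flat} we get $\log t_*\sim\ell$. Integrating Proposition \ref{P:plateau},
\[
b(t)=b(u_0)+(1+o(1))\,n\kappa\log(t/u_0)+O(n/\ell+D^2/\ell^2).
\]
The last term is $o(b)$, and $\log u_0=o(\ell)$. Comparing this with the same formula at $t=t_*$ proves both claims.
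\end{proof}

\subsection{The contribution of the circle}

Let $q$ be the function on $\R/\Z$ given by $q(z)=z(1-z)$ for $z\in[0,1]$.

\begin{prop}\label{P:hit}
Uniformly over $x,y\in\Gamma$,
\[
\E_xT_y=\tc\,q(\vartheta(x)-\vartheta(y))+n\int_0^{t_*}\big(p_u-p_u(x,y)\big)\dd u+o(b+\tc/\ell).
\]
The middle term lies between $0$ and $b$.
\end{prop}

\begin{proof}
Complete the $f_\theta$ to an orthonormal eigenbasis. The part of \eqref{e:hit} coming from $u>t_*$ equals
\[
\frac12\sum_{f}\frac{e^{-\lambda t_*}}\lambda|f(x)-f(y)|^2,
\]
where the sum is over the nonconstant basis elements $f$, and $\lambda$ is the eigenvalue of $f$. Let $s_*=\ell^3/D$. Every basis element other than the $f_\theta$ with $|\theta|\le s_*$ has $\lambda t_*\ge\ell^2/2$. Together these contribute at most $n\trel e^{-\ell^2/2}$, which is negligible.

Next consider $\theta=j\theta^*$ with $0<|j|\le s_*/\mu_1\asymp\ell^3$. Write $z=\vartheta(x)-\vartheta(y)$. By Proposition \ref{P:spectrum} and \eqref{e:mu1},
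\[
\lambda_\theta=(1+O(s_*))\frac{j^2}{\trel},\qquad\tfrac12|f_\theta(x)-f_\theta(y)|^2=1-\cos(2\pi jz)+O(s_*).
\]
Dropping the factor $e^{-\lambda_\theta t_*}$ costs at most a constant times $\sum_{j\ge1}\min(t_*,D^2/j^2)\lesssim D^2/\ell^2$. Extending the sum to all $j\ne0$ costs $O(D^2/\ell^3)$. So these terms contribute
\[
\trel\sum_{j\ne0}\frac{1-\cos(2\pi jz)}{j^2}+O(D^2/\ell^2)=\tc\,q(z)+O(\tc/\ell^2).
\]

It remains to treat $\theta\notin\Z\theta^*$ with $|\theta|\le s_*$. Such $\theta$ have $|\theta|\ge\mu_2$, so we may assume $\mu_2\le s_*$. The function $\mathcal N(s)/s^2$ is nondecreasing for $s\ge\mu_2$, and there are $O(\log\ell)$ dyadic scales between $\mu_2$ and $s_*$. So these terms contribute at most
\[
O(\log\ell)\,\mathcal N(s_*)/s_*^2 .
\]
On the other hand, for $\rho^{-2}\le u\le s_*^{-2}$ we have $np_u\gtrsim\mathcal N(u^{-1/2})\ge\mathcal N(s_*)/(s_*^2u)$. Since $s_*^{-2}\le t_*$ and $\log(\rho/s_*)\gtrsim\ell$, integration gives $b\gtrsim\ell\,\mathcal N(s_*)/s_*^2$. The remaining terms therefore contribute $o(b)$.
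\end{proof}

\begin{corollary}\label{C:thit}
We have $\thit=\tc/4+b+o(b+\tc/\ell)$. Equivalently,
\[
a(\Gamma)=(1+o(1))\frac{b\ell}{\tc}+o(1).
\]
\end{corollary}

\begin{proof}
The upper bound follows from $q\le1/4$. For the lower bound choose $y$ with $\vartheta(y)=\frac12+O(1/D)$. Then $d(o,y)\gtrsim D$. By \eqref{e:CV} with $r=D/\ell$, the middle term in Proposition \ref{P:hit} equals $b-o(1)$ for the pair $o,y$.
\end{proof}

\subsection{The maximum of the free field above an arc}

\begin{prop}\label{P:max}
Suppose that $W\subset\Gamma$ contains a ball of radius $D/\ell$, and that $\vartheta(W)$ lies in an arc of length $\varepsilon\le1$. Then
\[
\sqrt{b\ell}-o\big(\sqrt{b\ell+\tc}\big)\le M(W)\le\sqrt{b\ell}+\sqrt{\varepsilon\tc}+o\big(\sqrt{b\ell+\tc}\big).
\]
\end{prop}

\begin{proof}
Both bounds use the Sudakov--Fernique inequality: among centred Gaussian fields, larger mean square increments give a larger expected maximum.

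Let $z_x\in[0,\varepsilon]$ be the position of $\vartheta(x)$ along the arc. By Proposition \ref{P:hit}, $\E(\phi_x-\phi_y)^2\le\tc|z_x-z_y|+b'$ for some $b'=b+o(b+\tc/\ell)$. Compare $\phi$ with $\sqrt{\tc}\,w(z_x)+\sqrt{b'/2}\,Z_x$, where $w$ is a Brownian motion and the $Z_x$ are independent standard Gaussians. This gives $M(W)\le\sqrt{\varepsilon\tc}+\sqrt{b'\ell}$, which is the upper bound.

The lower bound is trivial if $b\ell=o(\tc)$. By passing to subsequences we may therefore assume that $b\gtrsim\tc/\ell$, and that the graphs are all thick or all thin. By Corollary \ref{C:concave}, $n=D^{2+o(1)}$. Lemma \ref{L:vol} with $s=1$ then gives
\begin{equation}\label{e:vlow}
V(r)\gtrsim r^2/\ell^2\qquad(1\le r\le D).
\end{equation}

\emph{Thick case.} For each $x$, at most $\ell u_0$ vertices $y$ satisfy $\int_0^{u_0}p_u(x,y)\dd u>1/\ell$, because these integrals sum to $u_0$. By \eqref{e:vlow}, $|W|=n^{1-o(1)}$. So we can greedily choose $n^{1-o(1)}$ points of $W$ such that the integral is at most $1/\ell$ for every pair. By \eqref{e:hitlow} and Corollary \ref{C:concave}, each pair has $\E_xT_y\ge(1-o(1))b$. Comparison with independent Gaussians of variance $(1-o(1))b/2$ gives $M(W)\ge(1-o(1))\sqrt{b\ell}$.

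\emph{Thin case.} Theorem \ref{T:TT}(a) with $k=2$ gives $V(r)\lesssim r^2\ell^2$ for $r\ge s_0$. Fix an integer $m\ge3$ and let $r_j=n^{(m-j)/(2m)}$ for $1\le j\le m-1$. We build a tree with generations $1,\dots,m-1$, whose root is the centre of the ball contained in $W$. The children of a point $x$ of generation $j\le m-2$ form a maximal $5r_{j+1}$-separated subset of the ball of radius $r_j$ around $x$. By \eqref{e:vlow}, their number is at least
\[
V(r_j)/V(5r_{j+1})\ge n^{1/m-o(1)} .
\]
All descendants of a point of generation $j$ lie within distance $2r_j$ of it. In particular the leaves lie in $W$. Moreover, two leaves $x,y$ whose last common ancestor is in generation $j$ satisfy $d(x,y)\ge r_{j+1}$. Use \eqref{e:hitlow}, \eqref{e:CV} and Corollary \ref{C:concave} with $t=r_{j+1}^2/\ell^2$. We obtain
\[
\E_xT_y\ge\Big(\frac{m-1-j}m-o(1)\Big)b .
\]
So the increments of $\phi$ on the leaves dominate those of a branching random walk on this tree, with independent Gaussian steps of variance $(1-o(1))b/(2m)$. Following the largest step in each of the $m-2$ generations gives
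\[
M(W)\ge(1-o(1))(m-2)\sqrt{\frac b{2m}}\sqrt{\frac{2\ell}m}=\Big(1-\frac2m-o(1)\Big)\sqrt{b\ell}.
\]
Since $m$ is arbitrary, the proof is complete.
\end{proof}

\section{Convergence of the cover time}\label{S:proof}

By passing to subsequences, we may assume that \eqref{e:flat} either always holds or always fails.

If it fails, then \eqref{DC} holds, and $\taucov/(\thit\ell)\to1$ in probability by \cite[Theorem 1.1]{BHT}. Also $\trel\le2dD^2=o(n)=o(\thit)$. So $a(\Gamma)\to\infty$ and Theorem \ref{T:main}(a) holds. In the next two subsections we assume \eqref{e:flat}. Corollary \ref{C:thit} then gives $\liminf a(\Gamma)\ge0$.

Convergence of moments is automatic in all cases. Indeed, if $\P(\taucov>t)\le1/2$, then transitivity and the Markov property give $\P(\taucov>jt)\le2^{-j}$ for all $j\ge1$.

\subsection{The concentrated case}

\begin{proof}[Proof of Theorem \ref{T:main}(a)]
By Corollary \ref{C:thit}, we have $\tc=o(b\ell)$, $\thit=o(b\ell)$ and $\thit-\tc/4\sim b$. Proposition \ref{P:max} with $W=\Gamma$ gives $M(\Gamma)\sim\sqrt{b\ell}$. By Corollary \ref{C:cover}, $\taucov/(b\ell)\to1$ in probability.
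\end{proof}

\subsection{When concentration fails}

\begin{proof}[Proof of Theorem \ref{T:main}(b)]
Now $b\ell/\tc\to a$ by Corollary \ref{C:thit}. So Proposition \ref{P:hit} gives, uniformly in $x$ and $y$,
\begin{equation}\label{e:circlehit}
\E_xT_y=\tc\,q(\vartheta(x)-\vartheta(y))+o(\tc).
\end{equation}
Fix $\delta>0$ and a large integer $m$. Choose vertices $v_0=o,v_1,\dots,v_{m-1}$ with $\vartheta(v_i)=i/m+O(1/D)$. We will let $n\to\infty$, then $m\to\infty$, and then $\delta\to0$. For $a'\ge0$ define
\[
\tau_m(a')=\inf\Big\{t:\min_iL_t(v_i)>a'\tc\Big\},\qquad J_t=\frac1m\sum_iL_t(v_i).
\]

\emph{Step 1: reduction to the local times at the $v_i$.} Let $W_i$ be the set of $x$ such that $\vartheta(x)$ is within $1/m$ of $\vartheta(v_i)$. These sets cover $\Gamma$, and $W_i$ contains the ball of radius $D/\ell$ around $v_i$. By \eqref{e:circlehit} and Proposition \ref{P:max},
\[
\max_{x\in W_i}\E_{v_i}T_x\le\Big(\frac1m+o(1)\Big)\tc,\qquad\Big|\frac{M(W_i)}{\sqrt{\tc}}-\sqrt a\Big|\le\sqrt{2/m}+o(1).
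\]
Apply Lemma \ref{L:cover} with $\beta=m^{1/4}$. If $m$ is large enough in terms of $a$ and $\delta$, then with probability at least $1-4me^{-\sqrt m/2}$ we have $|L_{C_{W_i}}(v_i)/\tc-a|<\delta$ for all $i$. Put $a_\pm=\max(a\pm\delta,0)$. Since $\taucov=\max_iC_{W_i}$, on this event
\begin{equation}\label{e:sandwich}
\tau_m(a_-)\le\taucov\le\tau_m(a_+).
\end{equation}
When $a_-=0$, the first inequality holds because $\tau_m(0)=\max_iT_{v_i}$.

\emph{Step 2: the trace on the $v_i$.} Run the walk with the clock $J_t/\tc$. The result is a Markov chain on $m$ states with symmetric jump rates. During a commute between two vertices, the expected local time at any vertex equals the expected duration. By \eqref{e:circlehit}, the commute times of this chain therefore converge to $2q((i-j)/m)$. These are the commute times of the chain obtained by running $\sB$ with the clock $\mathsf J_t=\frac1m\sum_i\sL_t(i/m)$.

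A symmetric irreducible generator is a continuous function of its commute times. Indeed, its pseudo-inverse is a fixed multiple of the doubly centred matrix of commute times. So the jump rates converge, and the laws of the chains converge in total variation on bounded time intervals. Now $J_{\tau_m(a')}/\tc$ is the first time at which the chain has spent more than $a'/m$ at every state. Hence, for every $a'\ge0$,
\begin{equation}\label{e:traceconv}
J_{\tau_m(a')}/\tc\longrightarrow\mathsf J_{\Theta_m(a')}\quad\text{in distribution.}
\end{equation}

\emph{Step 3: comparison of the clocks.} We have $J_t-t=\int_0^tf(X_s)\dd s$, where $f=\frac nm\sum_i\mathbf 1_{\{v_i\}}-1$. The function $\psi(x)=-\frac1m\sum_i\E_xT_{v_i}$ solves $(I-P)\psi=f$. Since $q$ is $1$-Lipschitz, \eqref{e:circlehit} shows that $\omega:=\max\psi-\min\psi\le(2/m+o(1))\tc$. For all $x$ and $t$,
\[
\Big|\E_x\int_0^tf(X_s)\dd s\Big|=|\psi(x)-\E_x\psi(X_t)|\le\omega .
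\]
Using the Markov property and then $|f|\le f+2$, we get
\begin{equation}\label{e:clock}
\E(J_t-t)^2\le2\omega\,\E\int_0^t|f(X_s)|\dd s\le2\omega(2t+\omega).
\end{equation}

\emph{Conclusion.} Fix $t>0$. By \eqref{e:clock}, $|J_{t\tc}/\tc-t|\le\delta$ except with a probability which vanishes as $n\to\infty$ and then $m\to\infty$. Since $J$ is nondecreasing, \eqref{e:sandwich} and \eqref{e:traceconv} give
\begin{align*}
\limsup_n\P(\taucov\le t\tc)&\le\P\big(\mathsf J_{\The_m(a_-)}\le t+\delta\big)+\varepsilon_m,\\
\limsup_n\P(\taucov>t\tc)&\le\P\big(\mathsf J_{\Theta_m(a_+)}\ge t-\delta\big)+\varepsilon_m,
\end{align*}
where $\varepsilon_m\to0$ as $m\to\infty$. By continuity of $\sL$, we have $\mathsf J_t\to t$ locally uniformly as $m\to\infty$. So $\mathsf J_{\Theta_m(a_\pm)}\to\Theta(a_\pm)$ almost surely, by Lemma \ref{L:circle}. By the same lemma, $\Theta(a_\pm)\to\Theta(a)$ almost surely as $\delta\to0$. The two upper limits are thus at most $\P(\Theta(a)\le t)$ and $\P(\Theta(a)\ge t)$ respectively. This is the required convergence.
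\end{proof}

\subsection{Sharpness of Matthews' bound}

\begin{proof}[Proof of Corollary \ref{C:main}]
If $\trel=o(\thit)$, then $a(\Gamma)\to\infty$ and Theorem \ref{T:main}(a) gives $\tcov\sim\thit\ell$. Conversely, suppose that $\tc\ge c\thit$ along a subsequence, for some $c>0$. Along a further subsequence one of the two cases of Theorem \ref{T:main} holds. In case (a), $\tcov\le(1-c/4+o(1))\thit\ell$. In case (b), $\tcov=O(\tc)=O(\thit)$. In neither case is $\tcov\sim\thit\ell$.

The last assertion follows from $\trel\le2dD^2$ and $\thit\ge(n-1)/2$.
\end{proof}

\section{A graph of large degree for which Matthews' bound is not sharp}\label{S:counter}

\begin{proof}[Proof of Proposition \ref{P:counter}]
Let $\Gamma$ be the Cartesian product of $\Z_N^2$ with the complete graph on $N$ vertices. Then $n=N^3$ and $d=N+3$. On functions that are constant on each copy of the complete graph, the eigenvalues of $I-P$ are $4/d$ times those of the torus. On the orthogonal complement they are at least $N/d\ge1/2$. Hence
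\[
\trel\asymp N\cdot N^2=n,\qquad\thit\ge\sum_{i\ge2}\frac1{\lambda_i}\gtrsim N\cdot N^2\log N\asymp n\log n .
\]
In particular $\trel=o(\thit)$.

Write $\phi=\phi'+\phi''$ according to the same orthogonal decomposition. The field $\phi'$ takes only $N^2$ values, each of variance at most $\frac12\sum_{i\ge2}1/\lambda_i\le\thit/2$. The field $\phi''$ has variance at most $n$ at each vertex. Therefore
\[
M(\Gamma)\le\sqrt{\thit\log(N^2)}+\sqrt{2n\log n}=(1+o(1))\sqrt{\tfrac23\thit\log n}.
\]
Corollary \ref{C:cover} holds for any degree, so $\taucov\le(\frac23+o(1))\thit\log n$ with probability tending to one. The tail bound at the start of Section \ref{S:proof} gives the same estimate for $\tcov$.
\end{proof}

\end{document}
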